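\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\operatorname{GL}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{The order of Dwork's pure slope $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the pure slope $L$-functions of an overconvergent
$F$-isocrystal of rank $r$ on an $n$-dimensional variety over a finite field
have finite order: they have $O(t^{n+r-1})$ zeros and poles of slope at most
$t$. Wan obtained this bound for unit root parts of rank one. Our estimate
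holds in any rank, applies to the unit root zeta function of any family of
varieties, and is polynomial in the moment $k$. The proof treats Frobenius as
a hyperbolic linear map and writes the $L$-function as a finite product of
Fredholm determinants and their inverses. We also show that, unlike in rank
one, the dependence on $k$ cannot be removed. For an explicit family of curves
of genus four, the $p$-adic limit of the moment zeta functions is not
meromorphic at a generic $p$-adic weight.
\end{abstract}

\maketitle

\section{Introduction}
\label{in}

This paper bounds the growth of Dwork's pure slope $L$-functions in terms of
the dimension of the base, the rank of the coefficients and the multiplicity
of the slope. As a consequence, the unit root zeta function of any family of
varieties over a finite field has polynomially many zeros and poles below a
given slope. We also give an example in which the $p$-adic interpolation of
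these functions is not meromorphic.

The problem arises when one asks how the $p$-adic pieces of a zeta function
vary in a family; see \cite{W4} for a survey. Let $X$ be a variety over
$\FF_q$, of characteristic $p$, and let $M$ be an overconvergent
$F$-isocrystal on $X$. For $x\in X(\FF_{q^m})$ let $F_{x,m}$ be the $m$-th
iterate of Frobenius on the fibre at $x$. The slope of an eigenvalue $\lambda$
of $F_{x,m}$ is $\ord_q\lambda/m$. For $s\in\QQ$ and $k\in\ZZ$, the $k$-th
power $L$-function of slope $s$ is
\begin{equation}
\label{eq:L}
L_{s,k}(M,T)=\exp\Big(\sum_{m=1}^\infty\frac{T^m}{m}
\sum_{x\in X(\FF_{q^m})}\ \sum_{\lambda\text{ of slope }s}\lambda^k\Big).
\end{equation}
The part of $M$ of slope $s$ is rarely overconvergent, so the usual trace
formulas do not apply to it. Dwork \cite{Dw2} conjectured that \eqref{eq:L} is
nevertheless meromorphic on $\CC_p$, and Wan proved this in
\cite{W1}, \cite{W2}, \cite{W3}.

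The next problem, which Wan calls the $p$-adic Riemann hypothesis for these
functions, is to describe the absolute values of their zeros and poles. Let
$N_{s,k}(t)$ be the number of zeros and poles, with multiplicity, in the disc
$|T|\le q^{sk+t}$. We say that the function has {\em finite order} if
$N_{s,k}(t)$ is bounded by a polynomial in $t$. For a module of rank $r$ on
$\mathbb A^n$ which is ordinary at slope zero, with a unit root part of
{\em rank one}, Wan \cite[Theorems 1.2 and 1.3]{W3} proved that
\begin{equation}
\label{eq:wan}
N_{0,k}(t)\le C(1+t)^{n+r-1},\qquad C\text{ independent of }k.
\end{equation}
In rank one the functions also remain meromorphic when $k$ is replaced by a
$p$-adic weight; see \cite{W3}, and Grosse-Kl\"onne \cite{GK} for the whole
weight space.

In higher rank, the proofs of meromorphy in \cite{W2} and \cite{GK} pass
through an infinite product of auxiliary $L$-functions. As far as we know, no
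polynomial bound has been obtained from them, even for $k=1$. Wan points out
that uniformity fails for trivial reasons if one takes tensor powers of the
unit root part, and that for the $k$-th powers \eqref{eq:L} the higher rank
case raises open questions (\cite[Section 1]{W3}, which refers to
\cite[Section 8]{W2}). We show that the polynomial bound in \eqref{eq:wan}
holds in every rank, and that its uniformity in $k$ does not.

With the conventions of Section \ref{iso}, the main result is

\medskip
\noindent
{\bf Theorem 1.} {\em Let $M$ be an overconvergent $F$-isocrystal of rank $r$
on a variety $X/\FF_q$ of dimension $n$. Suppose that the slope $s$ has
multiplicity at most $\rho$ at every point, where $1\le\rho\le r$. Then there
is a constant $C$ such that for every $k\in\ZZ$ we have
$L_{s,k}(M,T)=D_k^+(T)/D_k^-(T)$, where $D_k^\pm$ are entire,
$D^\pm_k(0)=1$, and for $t\ge0$
\begin{equation}
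\label{eq:main}
\log\max_{|T|\le q^{sk+t}}|D_k^\pm(T)|\le
C(1+t)^{n+r-\rho+1}(1+t+|k|)^{\rho-1}.
\end{equation}
The coefficients of $D_k^\pm$ lie in a finite extension of $\QQ_p$ which does
not depend on $k$.}

\medskip

The proof does not use Wan's theorem, so it also gives a new proof of Dwork's
conjecture for isocrystals. We never restrict Frobenius to its part of slope
$s$. Instead we keep the whole Frobenius matrix, which is overconvergent, and
invert it in its expanding directions. Eigenvalues of different sizes are then
separated by a Laurent expansion.

Jensen's formula turns \eqref{eq:main} into

\medskip
\noindent
{\bf Corollary 1.} {\em Under the assumptions of Theorem 1, for all
$k\in\ZZ$ and $t\ge0$,
\begin{equation}
\label{eq:count}
N_{s,k}(t)\le C(1+t)^{n+r-\rho}(1+t+|k|)^{\rho-1}.
\end{equation}}

\medskip

For fixed $k$ the exponent is $n+r-1$, whatever the value of $\rho$. For
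$\rho=1$ we obtain \eqref{eq:wan} for any base and any slope, with no
ordinarity assumption.

Dwork's original setting is that of a morphism $f:Y\to X$ of varieties over
$\FF_q$. For $x\in X(\FF_{q^m})$ write the zeta function of the fibre as
$\prod_\lambda(1-\lambda T)^{-\epsilon_\lambda}$, $\epsilon_\lambda=\pm1$.
Define $Z_{s,k}(f,T)$ by \eqref{eq:L}, with $\epsilon_\lambda\lambda^k$ in
place of $\lambda^k$. The case $s=0$ is the unit root zeta function of $f$.

\medskip
\noindent
{\bf Corollary 2.} {\em For every morphism $f$ of varieties over $\FF_q$ and
every $s\in\QQ$ there are constants $C$ and $D$ such that, for all $k\in\ZZ$
and $t\ge0$, the function $Z_{s,k}(f,T)$ has at most $C(1+t+|k|)^D$ zeros and
poles in $|T|\le q^{sk+t}$.}

\medskip

To see that some dependence on $k$ is needed, take $q=p\equiv1\pmod 5$ and
$X=\mathbb P^1\setminus\{0,1,\infty\}$. Let $f$ be the family of smooth
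projective curves
\begin{equation}
\label{eq:curve}
C_x:\quad w^5=z(z-1)(z-x).
\end{equation}
Its moment zeta functions
\[
Z_k(T)=\exp\Big(\sum_{m=1}^\infty\frac{T^m}m\sum_{x\in X(\FF_{p^m})}
\#C_x(\FF_{p^{mk}})\Big),\qquad k\ge1,
\]
are rational. Let $\mathcal K$ be the set of positive multiples of $p^2-1$,
which is dense in $\ZZ_p$. If $k\in\mathcal K$ tends to $+\infty$ and tends
$p$-adically to $\kappa\in\ZZ_p$, then $Z_k$ converges coefficientwise to a
power series $\mathcal Z_\kappa$.

\medskip
\noindent
{\bf Theorem 2.} {\em For the family \eqref{eq:curve}:

\noindent
{\rm(a)} the number of zeros and poles of $Z_{0,k}(f,T)$ in $|T|\le p$ is
unbounded as $k$ runs through the elements of $\mathcal K$ in any nonempty
open subset of $\ZZ_p$;

\noindent
{\rm(b)} for all $\kappa$ in a dense $G_\delta$ subset of $\ZZ_p$, the series
$\mathcal Z_\kappa$ is not meromorphic on any disc about $0$ of radius greater
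than $p$.}

\medskip

Thus Dwork's conjecture does not extend to $p$-adic weights in higher rank,
even for smooth proper families of curves. The obstruction is archimedean: it
comes from Deligne's bound on complex absolute values.

We do not claim that the exponents in \eqref{eq:count} are optimal. Also, Wan
allows Frobenius modules without a connection, whereas we use the connection
to restrict to subvarieties and to choose the lift of Frobenius.

Sections \ref{iso}--\ref{hyp} prepare the proof of Theorem 1, which is given
in Section \ref{est}. Corollary 2 is proved in Section \ref{fam} and Theorem 2
in Section \ref{ex}.

\section{Overconvergent $F$-isocrystals}
\label{iso}

Let $K$ be a finite extension of $\QQ_p$ with ring of integers $R$,
uniformizer $\pi$ and residue field $\FF_q$. We normalize $|p|=1/p$. A variety
is a reduced separated scheme of finite type over $\FF_q$. Isocrystals have
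coefficients in $K$ and a $K$-linear $q$-th power Frobenius; see \cite{Ke3}
for an introduction. We may adjoin a root of $\pi$ to $K$ at any time, since
this does not change \eqref{eq:L}.

Let $B=R[y_1,\dots,y_n]^\dagger$ be the ring of power series over $R$ which
converge on some polydisc of radius greater than $1$. Let $\sigma$ be its
$R$-linear endomorphism $y_i\mapsto y_i^q$. We use the following standard
facts about weak completions (see \cite{vdP}). A finite \'etale cover
$V\to\mathbb A^n$ lifts functorially to a finite \'etale $B$-algebra $A$, and
$\sigma$ extends uniquely to a lift of Frobenius on $A$. The ring $A$ is
noetherian and $\pi$ lies in its Jacobson radical. Hence the $\pi$-adic
completion $\widehat A$ is faithfully flat over $A$, and
$A_K\cap\widehat A=A$, where $A_K=A\otimes_RK$. By the Quillen--Suslin theorem
and Nakayama's lemma, $A$ is a free $B$-module.

Each $x\in V(\overline\FF_q)$ has a unique lift $\hat x:A\to\CC_p$ lying over
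a Teichm\"uller point of $\mathbb A^n$, and $\hat x\circ\sigma$ is the lift of
$x^q$. For a square matrix $W$ over $A_K$ we put
\[
W_{x,m}=\hat x\big(W\,\sigma(W)\cdots\sigma^{m-1}(W)\big).
\]
An overconvergent $F$-isocrystal on $V$ gives a finite projective $A_K$-module
with a $\sigma$-linear Frobenius. If this module is free and Frobenius has
matrix $\Phi$, then $F_{x,m}$ has matrix $\Phi_{x,m}$ for
$x\in V(\FF_{q^m})$. A change of basis replaces $\Phi$ by
$g^{-1}\Phi\,\sigma(g)$.

We need three results about a smooth irreducible variety $X$ of dimension
$n\ge1$.

\begin{enumerate}
\item (Kedlaya \cite{Ke1}.) Some dense open subset of $X$ is finite \'etale
over $\mathbb A^n$.
\item (Grothendieck, Katz \cite{Ka2}; see \cite[Theorem 3.12, Corollary
4.2]{Ke3}.) The slopes of a convergent $F$-isocrystal are constant on a dense
open set. There it has a filtration by convergent $F$-isocrystals whose graded
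pieces are isoclinic, with increasing slopes.
\item (Katz \cite[Proposition 4.1.1]{Ka1}, Crew \cite[Theorem 2.1]{Cr}.) A
unit root convergent $F$-isocrystal comes from a lisse sheaf $\Lambda$ of free
$R$-modules. On any formal lift of an affine open set, with any lift of
Frobenius, it has a projective lattice on which the linearized Frobenius is an
isomorphism. The reduction of this lattice modulo $\pi$ is the vector bundle
$(\Lambda/\pi)\otimes_{\FF_q}\mathcal O$.
\end{enumerate}

The filtration in (2) is not overconvergent in general, but an approximation
to it will be enough. A congruence modulo $\pi^j$ between matrices over $A_K$
means that their difference has entries in $\pi^jA$.

\begin{lem}
\label{l:form}
Let $M$ be an overconvergent $F$-isocrystal on a smooth irreducible variety of
dimension $n\ge1$. After adjoining a root of $\pi$ to $K$, there is a dense
open set $V$, finite \'etale over $\mathbb A^n$, with the following
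properties. The slopes are constant on $V$, and they are even multiples of
$\ord_q\pi$. Each of $M$ and $M^\vee$ has a basis over $A_K$ in which
Frobenius has the form
\begin{equation}
\label{eq:form}
\begin{gathered}
\Phi=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad
a\in\GL_e(A_K),\qquad a^{-1}\equiv0\pmod{\pi^2},\\
b\equiv0,\quad c\equiv0,\quad
d\equiv\begin{pmatrix}d_0&0\\0&0\end{pmatrix}\pmod\pi,
\qquad d_0\in\GL_\rho(A).
\end{gathered}
\end{equation}
Here $e$ is the number of negative slopes of the isocrystal in question, and
$\rho$ is the multiplicity of the slope $0$ on $V$.
\end{lem}

\begin{proof}
Shrink the variety so that (2) applies, and enlarge $K$ so that the slopes are
$\nu_i\ord_q\pi$ with even integers $\nu_1<\nu_2<\cdots$. After its Frobenius
is divided by $\pi^{\nu_i}$, the $i$-th graded piece is a unit root
isocrystal. Shrink again, so that the vector bundles attached by (3) to the
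graded pieces of $M$ and of $M^\vee$ are trivial. These conditions do not
involve a lift of Frobenius. Now choose $V$ by (1).

The lattices in (3) are then free over $\widehat A$. So over $\widehat A_K$
there is a basis in which Frobenius is block upper triangular, with diagonal
blocks $\pi^{\nu_i}G_i$, where $G_i$ is invertible over $\widehat A$.
Multiplying the basis vectors of the $i$-th block by $\pi^{iL}$, with $L$
large, makes the entries of the other blocks lie in $\pi\widehat A$.

The $A_K$-module is dense in its extension to $\widehat A_K$, so we can
replace the basis vectors by nearby elements of it. These form a basis over
$\widehat A_K$, hence over $A_K$ by faithful flatness. If the approximation is
close enough, the new matrix $\Phi$ still differs from
$\diag(\pi^{\nu_i}G_i)$ by a matrix over $\pi\widehat A$.

Let $a$ be the block formed by the negative $\nu_i$, and let $\Delta$ be the
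corresponding part of $\diag(\pi^{\nu_i}G_i)$. Then $\Delta^{-1}$ has entries
in $\pi^2\widehat A$, and $a=\Delta(1+\Delta^{-1}(a-\Delta))$. So $a$ is
invertible over $\widehat A_K$, hence over $A_K$, and $a^{-1}$ has entries in
$\pi^2\widehat A$. All the assertions now follow from
$A_K\cap\widehat A=A$.
\end{proof}

\section{Properties of the Fredholm determinant}
\label{fd}

Let $V\to\mathbb A^n$ be finite \'etale of degree $\delta$, with lift $A$, and
let $U\subset V$ be the inverse image of the torus $\mathbb G_m^n$. For a
finite square matrix $W$ over $A_K$ put
\begin{equation}
\label{eq:D}
S_m=\sum_{x\in U(\FF_{q^m})}\tr W_{x,m},\qquad
D_A(W,T)=\exp\Big(-\sum_{m=1}^\infty\frac{S_m}{(q^m-1)^n}\frac{T^m}m\Big).
\end{equation}
Expanding $(q^m-1)^n$ gives the formal identity
\begin{equation}
\label{eq:LD}
\exp\Big(\sum_{m=1}^\infty S_m\frac{T^m}m\Big)
=\prod_{l=0}^nD_A(W,q^lT)^{(-1)^{n-l+1}\binom nl}.
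\end{equation}

For $\eta>1$ and $f=\sum f_\mu y^\mu\in B_K$ let
$|f|_\eta=\sup|f_\mu|\eta^{|\mu|}$. For a matrix we take the maximum over its
entries. Fix a basis of $A$ over $B$, and for $f\in A_K$ let $\|f\|_\eta$ be
the norm of the matrix of multiplication by $f$. This norm is ultrametric and
submultiplicative, and $\|1\|_\eta=1$. For a given $f$ it is finite when
$\eta$ is close to $1$. Since $|\cdot|_\eta$ is continuous in $\eta$,
\begin{equation}
\label{eq:small}
f\in\pi A\ \Longrightarrow\ \|f\|_\eta<1\quad\text{for $\eta$ close to $1$}.
\end{equation}
Let $E$ be the matrix of $\sigma:A\to A$ in our basis. We only consider $\eta$
for which $|E|_\eta<\infty$.

The next proposition is Dwork's trace formula \cite{Dw1} together with the
usual estimate of minors \cite{Se}. We give the proof because the constants
must not depend on the size of $W$.

\begin{prop}
\label{p:det}
The function $D_A(W,T)$ is entire. Suppose that $W$ is indexed by a finite set
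$\mathcal I$ and that, for some $\theta>0$ and $h:\mathcal I\to\NN$,
\[
\|W_{IJ}\|_\eta\le C_0\,\theta^{(h(I)+h(J))/2},\qquad I,J\in\mathcal I.
\]
Then, with $C_1=C_0|E|_\eta$,
\begin{equation}
\label{eq:prod}
\max_{|T|\le q^t}|D_A(W,T)|\le\prod_{I\in\mathcal I}\prod_{\mu\in\NN^n}
\max\big(1,\,C_1q^t\theta^{h(I)}\eta^{-(q-1)|\mu|}\big)^{\delta}.
\end{equation}
\end{prop}

\begin{proof}
Regard $A_K^{\mathcal I}$ as a free $B_K$-module, and let
$G=\sum_\gamma G_\gamma y^\gamma$ be the matrix of the $\sigma$-linear map
$\varphi(f)=W\sigma(f)$. Its $(I,J)$ block is the matrix of multiplication by
$W_{IJ}$ times $E$.

Let $\hat y$ be a point whose coordinates are $(q^m-1)$-th roots of unity.
Then $\varphi^m$ induces a linear map on the fibre at $\hat y$, with matrix
$G(\hat y)G(\hat y^q)\cdots G(\hat y^{q^{m-1}})$. This fibre is the space of
$\CC_p^{\mathcal I}$-valued functions on the geometric points $x$ of $V$ above
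the reduction of $\hat y$, and $(\varphi^mf)(x)=W_{x,m}f(x^{q^m})$. Only
points with $x^{q^m}=x$ contribute to the trace. Hence
\[
S_m=\sum_{\hat y}\tr\big(G(\hat y)\cdots G(\hat y^{q^{m-1}})\big)
=(q^m-1)^n\sum\tr(G_{\gamma_0}\cdots G_{\gamma_{m-1}}),
\]
where the last sum is over $\gamma_i\in\NN^n$ with
$\sum_iq^i\gamma_i\equiv0\pmod{q^m-1}$. Such a sequence can be written
uniquely as $\gamma_i=q\mu_{i+1}-\mu_i$ with $\mu_i\in\NN^n$, $i\in\ZZ/m$:
take $\mu_j=(q^m-1)^{-1}\sum_{i=0}^{m-1}q^i\gamma_{i+j}$. Let $\Psi$ be the
infinite block matrix $(G_{q\nu-\mu})_{\mu,\nu\in\NN^n}$, where $G_\gamma=0$
for $\gamma\notin\NN^n$. We have shown that $S_m=(q^m-1)^n\tr\Psi^m$.

An entry of $\Psi$ in a row belonging to $(\mu,I)$ and a column belonging to
$(\nu,J)$ is bounded by
\[
C_1\,\theta^{(h(I)+h(J))/2}\,\eta^{|\mu|-q|\nu|}.
\]
Every $W$ satisfies such a bound for some $\eta$, with $h=0$. So $\Psi$ is the
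matrix of a compact operator on a weighted sequence space, and
$D_A(W,T)=\det(1-T\Psi)$ is entire \cite{Se}. Up to sign, the coefficient of
$T^l$ is the sum of the principal minors of size $l$. In each term of such a
minor, every index occurs once as a row and once as a column. The minor is
therefore bounded by the product of $C_1\theta^{h(I)}\eta^{-(q-1)|\mu|}$ over
its indices. There are $\delta$ indices for each pair $(\mu,I)$, and
\eqref{eq:prod} follows.
\end{proof}

We shall have good bounds for $W$ only after a change of basis on a cover.
The following lemma shows that this suffices.

\begin{lem}
\label{l:cover}
Let $V'\to V$ be finite \'etale of constant degree $\delta'\ge1$, with lift
$A\to A'$. For a finite square matrix $W$ over $A_K$ and any $t$,
\[
\max_{|T|\le q^t}|D_A(W,T)|\le\max_{|T|\le q^t}|D_{A'}(W,T)|.
\]
\end{lem}

\begin{proof}
The map $A'\otimes_{A,\sigma}A\to A'$ induced by $\sigma$ is an isomorphism,
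because it is one modulo $\pi$. So the projection
$P=\operatorname{Tr}_{A'/A}/\delta'$ of $A'_K$ onto $A_K$ commutes with
$\sigma$. It then commutes with the map $\varphi=W\sigma$ on
$(A'_K)^{\mathcal I}$.

Apply the preceding proof to the matrix of $\varphi(1-P)$ over $B_K$. On each
fibre, the trace of its $m$-th iterate is the trace of $\varphi^m$ for $A'$
minus the trace of $\varphi^m$ for $A$. Hence $D_{A'}(W,T)/D_A(W,T)$ is a
Fredholm determinant, and so is entire with constant term $1$. Its maximum on
a disc is at least $1$, and the maximum norm on a disc is multiplicative.
\end{proof}

\section{Hyperbolic matrices and their traces}
\label{hyp}

Let $\Phi=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be an
$r\times r$ matrix over a commutative ring, with $a$ invertible of size $e$.
The relation $(u',v')=\Phi(u,v)$ can be solved for $u$ and $v'$:
\begin{equation}
\label{eq:sharp}
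\begin{pmatrix}u\\v'\end{pmatrix}
=\Phi^\sharp\begin{pmatrix}u'\\v\end{pmatrix},\qquad
\Phi^\sharp=\begin{pmatrix}a^{-1}&-a^{-1}b\\ca^{-1}&d-ca^{-1}b\end{pmatrix}.
\end{equation}
If $\Phi$ expands $u$ and contracts $v$, then $\Phi^\sharp$ is a contraction.
This is the linear case of the pinning coordinates which Rugh \cite{Ru}
introduced for real analytic hyperbolic maps.

We define an infinite matrix $W(\Phi)$, indexed by pairs
$(\alpha,\beta)\in\NN^e\times\NN^{r-e}$, by substituting \eqref{eq:sharp} into
monomials:
\begin{equation}
\label{eq:W}
(\det a)^{-1}\,u^\alpha v'^{\beta'}
=\sum_{\alpha',\beta}W(\Phi)_{(\alpha',\beta'),(\alpha,\beta)}\,
u'^{\alpha'}v^\beta .
\end{equation}
This construction commutes with ring homomorphisms. By homogeneity an entry
vanishes unless $|\alpha|+|\beta'|=|\alpha'|+|\beta|$. So $W(\Phi)$ is the
direct sum of matrices $W_j(\Phi)$, $j\in\ZZ$, indexed by
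\[
\mathcal I_j=\{(\alpha,\beta):\ |\beta|-|\alpha|-e=j\}.
\]
For $e=0$, $W_j$ is the $j$-th symmetric power. For $0<e<r$ it has infinite
size.

If $g=\diag(g_1,g_2)$ is invertible and block diagonal, then
\eqref{eq:sharp} reads $u=g_1^{-1}u'$, $v'=g_2v$. So $W(g)$ preserves both
$|\alpha|$ and $|\beta|$, and $W(1)=1$. Making these substitutions in
\eqref{eq:W} gives, for such matrices $g$, $g'$ and an invertible scalar $z$,
\begin{equation}
\label{eq:fun}
W(g\Phi g')=W(g)W(\Phi)W(g'),\qquad W_j(z\Phi)=z^jW_j(\Phi).
\end{equation}

By the trace of a product of infinite matrices we mean the sum of the products
of entries over all closed sequences of indices. The terms of these sums will
always tend to $0$.

\begin{prop}
\label{p:trace}
Let $\Phi_1,\dots,\Phi_m$ be matrices over $\CC_p$ as above, and let
$F=\Phi_1\cdots\Phi_m$. Suppose that all entries of all the $\Phi_i^\sharp$
have absolute value less than $1$. Then, for $|z|=1$,
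\begin{equation}
\label{eq:trace}
\sum_{j\in\ZZ}z^j\tr\big(W_j(\Phi_1)\cdots W_j(\Phi_m)\big)
=\frac{(-1)^e}{\det(1-zF)}.
\end{equation}
\end{prop}

\begin{proof}
Replacing $\Phi_1$ by $z\Phi_1$ preserves the hypothesis. By \eqref{eq:fun} we
may therefore take $z=1$.

Use coordinates $(u_i,v_i)$, $i\in\ZZ/m$, on $\CC_p^{rm}$. Define a linear map
$\mathcal S(u,v)=(\tilde u,\tilde v)$ by
\[
(\tilde u_i,\tilde v_{i-1})=\Phi_i^\sharp(u_{i-1},v_i),\qquad 1\le i\le m.
\]
The pull-back of the monomial $\prod_iu_i^{\alpha_i}v_i^{\beta_i}$ under
$\mathcal S$ is $\prod_i\tilde u_i^{\alpha_i}\tilde v_{i-1}^{\beta_{i-1}}$.
The $i$-th factor involves only $u_{i-1}$ and $v_i$. By \eqref{eq:W}, the
coefficient of the monomial in its own pull-back is
\[
\prod_{i=1}^m\det a_i\cdot
W(\Phi_i)_{(\alpha_{i-1},\beta_{i-1}),(\alpha_i,\beta_i)}.
\]
The entries of $\mathcal S$ have absolute value less than $1$, so these
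coefficients tend to $0$ with the degree. Their sum is
$\sum_N\tr\Sym^N\mathcal S=\det(1-\mathcal S)^{-1}$ (MacMahon's master
theorem). The left side of \eqref{eq:trace} is therefore
\begin{equation}
\label{eq:mac}
\det(1-\mathcal S)^{-1}\prod_i(\det a_i)^{-1}.
\end{equation}

To compute this determinant, put
$(\xi_{i-1},\zeta_{i-1})=(u_{i-1},v_{i-1})-\Phi_i(u_i,v_i)$. The map
$(u,v)\mapsto(\xi,\zeta)$ has determinant $\det(1-F)$. From \eqref{eq:sharp},
\[
u_i-\tilde u_i=-a_i^{-1}\xi_{i-1},\qquad
v_{i-1}-\tilde v_{i-1}=\zeta_{i-1}-c_ia_i^{-1}\xi_{i-1}.
\]
This substitution is block triangular, and the cyclic shift of $m$ blocks of
size $e$ has sign $(-1)^{e(m-1)}$. Hence
\[
\det(1-\mathcal S)=(-1)^{e(m-1)}(-1)^{em}\det(1-F)\prod_i(\det a_i)^{-1}.
\]
Inserting this in \eqref{eq:mac} gives \eqref{eq:trace}.
\end{proof}

For an invertible matrix $F$ over $\CC_p$, with eigenvalues $\lambda$, put
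\[
P_k(F)=\sum_{|\lambda|\le1}\lambda^k\quad(k\ge1),\qquad
P_k(F)=-\sum_{|\lambda|>1}\lambda^k\quad(k\le0).
\]
Then
\begin{equation}
\label{eq:two}
\sum_{|\lambda|=1}\lambda^k=P_k(F)+P_{-k}(F^{-1}),\qquad k\ne0.
\end{equation}

\begin{prop}
\label{p:power}
Let $\Phi$ be as in Lemma \ref{l:form}. For $x\in V(\FF_{q^m})$ and $k\in\ZZ$,
\begin{equation}
\label{eq:power}
P_k(\Phi_{x,m})=\sum_{i=1}^r(-1)^{e+i-1}\,i\,
\tr(\wedge^i\Phi)_{x,m}\,\tr W_{k-i}(\Phi)_{x,m}.
\end{equation}
\end{prop}

\begin{proof}
Put $F=\Phi_{x,m}$. By \eqref{eq:form},
\[
(\pi\Phi)^\sharp=
\begin{pmatrix}\pi^{-1}a^{-1}&-a^{-1}b\\ca^{-1}&\pi(d-ca^{-1}b)\end{pmatrix}
\equiv0\pmod\pi.
\]
Apply Proposition \ref{p:trace} to the matrices
$\pi\hat x(\sigma^{i-1}\Phi)$ and use \eqref{eq:fun}. We find that on the
circle $|z|=|\pi|^m$
\[
\frac{1}{\det(1-zF)}=(-1)^e\sum_{j\in\ZZ}z^j\tr W_j(\Phi)_{x,m}.
\]
Logarithmic differentiation of $\det(1-zF)=\sum_i(-z)^i\tr\wedge^iF$ gives
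\[
\sum_\lambda\frac{z\lambda}{1-z\lambda}
=\frac{\sum_{i=1}^r(-1)^{i-1}i\,z^i\tr\wedge^iF}{\det(1-zF)}.
\]
Each eigenvalue satisfies $|\lambda|\le1$ or $|\lambda|\ge|\pi|^{-2m}$. On our
circle $z\lambda/(1-z\lambda)$ equals $\sum_{k\ge1}z^k\lambda^k$ in the first
case and $-\sum_{k\le0}z^k\lambda^k$ in the second. Comparing the coefficients
of $z^k$ proves \eqref{eq:power}.
\end{proof}

\noindent
{\bf Remark.} For $e=0$, \eqref{eq:power} is Wan's decomposition of a $k$-th
power into symmetric and exterior powers \cite[(1.5)]{W2}. In rank one he
isolates the unit root from that formula by a $p$-adic limit of symmetric
powers \cite{W1}, \cite{W3}. The matrices $W_j$ take the place of his limiting
modules. They need no limit in $k$, which is important in view of Theorem 2.

\section{Estimates in terms of the multiplicity of the slope}
\label{est}

Let $V$ and $\Phi$ be as in Lemma \ref{l:form}, with $\rho\ge1$, and let
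$U\subset V$ be as in Section \ref{fd}. For $1\le i\le r$ and $j\in\ZZ$ define
$D_{i,j}(T)\in1+TK[[T]]$ by \eqref{eq:D}, with
\[
S_m=\sum_{x\in U(\FF_{q^m})}\tr(\wedge^i\Phi)_{x,m}\,\tr W_j(\Phi)_{x,m}.
\]

\begin{prop}
\label{p:est}
The functions $D_{i,j}$ are entire. There is a constant $C$, independent of
$j$, such that for $t\ge0$
\begin{equation}
\label{eq:est}
\log\max_{|T|\le q^t}|D_{i,j}(T)|\le
C(1+t)^{n+r-\rho+1}(1+t+|j|)^{\rho-1}.
\end{equation}
\end{prop}

\begin{proof}
Split $v=(v_0,v_+)$ and $\beta=(\beta_0,\beta_+)$, where $v_0$ and $\beta_0$
consist of the first $\rho$ coordinates. Define the height of an index
$I=(\alpha,\beta)$ by
\[
h(I)=|\alpha|+|\beta_+|.
\]
On $\mathcal I_j$ the length $|\beta_0|=j+e+|\alpha|-|\beta_+|$ is determined
by $(\alpha,\beta_+)\in\NN^{r-\rho}$. Hence
\begin{equation}
\label{eq:num}
\#\{I\in\mathcal I_j:\ h(I)\le H\}\le(H+1)^{r-\rho}(|j|+e+H+1)^{\rho-1}.
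\end{equation}
Let $W_j^H$ denote the finite submatrix of $W_j$ on these indices.

The entries of $d_0$ may have norm greater than $1$ for every $\eta>1$, and
they occur in $W_j$ to high powers. We remove them by passing to a cover. Let
$V'\to V$ be the pull-back of the Lang map $g_0\mapsto g_0(g_0^{(q)})^{-1}$ of
$\GL_\rho$ along the reduction of $d_0$. It is finite \'etale of degree
$\#\GL_\rho(\FF_q)$. Let $A'$ be its lift. Lifting the tautological matrix on
$V'$ gives $g_0\in\GL_\rho(A')$ with
$g_0^{-1}d_0\sigma(g_0)\equiv1\pmod\pi$. Put
\[
g=\diag(1_e,g_0,1_{r-e-\rho}),\qquad\Phi'=g^{-1}\Phi\,\sigma(g).
\]
By \eqref{eq:form} and \eqref{eq:sharp},
\[
\Phi'^\sharp\equiv\diag(0,1_\rho,0)\pmod{\pi A'}.
\]
By \eqref{eq:small}, applied to $A'$, we can fix $\eta>1$ and $0<\theta<1$
such that the entries of $\Phi'^\sharp$ have norm at most $1$ in the middle
$\rho\times\rho$ block and at most $\theta$ elsewhere. We also arrange that
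$(\det a)^{-1}$ and the entries of $\Phi$ have finite norm. None of these
choices depends on $j$.

Consider the entry of $W(\Phi')$ in row $I'=(\alpha',\beta')$ and column
$I=(\alpha,\beta)$. By \eqref{eq:W} it is $(\det a)^{-1}$ times a sum of
products of entries of $\Phi'^\sharp$. Each product has $|\alpha|+|\beta'_+|$
factors from the rows belonging to $u$ and $v'_+$. It has
$|\alpha'|+|\beta_+|$ factors from the columns belonging to $u'$ and $v_+$.
All these factors lie outside the middle block, and the larger of the two
numbers is at least their mean. Thus
\begin{equation}
\label{eq:decay}
\|W(\Phi')_{I'I}\|_\eta\le\|(\det a)^{-1}\|_\eta\,\theta^{(h(I')+h(I))/2}.
\end{equation}

The matrix $W(g)$ preserves $\alpha$, $\beta_+$ and $|\beta_0|$, and so it
preserves heights. Hence \eqref{eq:fun} gives
\[
W_j^H(\Phi')=W_j^H(g)^{-1}\,W_j^H(\Phi)\,\sigma\big(W_j^H(g)\big).
\]
Such a change of basis does not alter the traces in \eqref{eq:D}. By Lemma
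\ref{l:cover},
\[
\max_{|T|\le q^t}\big|D_A(\wedge^i\Phi\otimes W_j^H(\Phi),T)\big|\le
\max_{|T|\le q^t}\big|D_{A'}(\wedge^i\Phi\otimes W_j^H(\Phi'),T)\big|.
\]
In view of \eqref{eq:decay}, Proposition \ref{p:det} applies to the right side
with constants independent of $j$ and $H$. A factor in \eqref{eq:prod} exceeds
$1$ only if $h(I)\le C(1+t)$ and $|\mu|\le C(1+t)$, and its logarithm is at
most $C(1+t)$. By \eqref{eq:num} the number of these factors is at most
\[
C(1+t)^{n}(1+t)^{r-\rho}(1+t+|j|)^{\rho-1}.
\]
So \eqref{eq:est} holds for $D_A(\wedge^i\Phi\otimes W_j^H(\Phi),T)$,
uniformly in $H$.

As $H\to\infty$ we have $\tr W_j^H(\Phi)_{x,m}\to\tr W_j(\Phi)_{x,m}$, because
the terms of the latter sum tend to $0$. These determinants therefore converge
coefficientwise to $D_{i,j}$. For a series $\sum c_lT^l$, the inequality
\eqref{eq:est} is a bound on each $|c_l|q^{lt}$, so it passes to the limit. As
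it holds for all $t$, the limit is entire.
\end{proof}

\medskip
\noindent
{\em Proof of Theorem 1.}
Enlarge $K$ so that it contains an element $\gamma$ with $\ord_q\gamma=-s$.
Multiplying Frobenius by $\gamma$ gives an isocrystal $M'$ with
$L_{0,k}(M',T)=L_{s,k}(M,\gamma^kT)$. We may therefore assume that $s=0$.

The function \eqref{eq:L} is the product of the corresponding functions for an
open subset and for its complement. The right side of \eqref{eq:main} is
nondecreasing in $n$ and in $\rho$. By noetherian induction it is enough to
prove the theorem on some nonempty open subset of $X$, chosen independently of
$k$. So we may assume that $X$ is smooth and irreducible and that the slope $0$
has constant multiplicity. If this multiplicity is $0$, the $L$-function is
$1$. Otherwise we may take $\rho$ equal to it.

If $X$ is a point of degree $m$, then
$L_{0,k}=\prod_{|\lambda|=1}(1-\lambda^kT^m)^{-1}$ and \eqref{eq:main} is
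clear. If $n\ge1$, take $V$ from Lemma \ref{l:form} and work on $U\subset V$.
For $k=0$ the $L$-function is the $\rho$-th power of the zeta function of $U$.
This is rational \cite{Dw1}, and again \eqref{eq:main} is clear.

Let $k\ne0$. The Frobenius eigenvalues of $M^\vee$ are the inverses of those
of $M$. So \eqref{eq:two} gives, on $U$,
\[
L_{0,k}(M,T)=Q_k(M,T)\,Q_{-k}(M^\vee,T),
\]
where
\[
Q_k(M,T)=\exp\Big(\sum_{m=1}^\infty\frac{T^m}m
\sum_{x\in U(\FF_{q^m})}P_k(F_{x,m})\Big).
\]
By Proposition \ref{p:power} and the formal identity \eqref{eq:LD},
\begin{equation}
\label{eq:finite}
Q_k(M,T)=\prod_{i=1}^r\prod_{l=0}^n
D_{i,k-i}(q^lT)^{(-1)^{e+i+n-l}\,i\binom nl}.
\end{equation}
The same holds for $M^\vee$, with its own $\Phi$ and $e$. The number of
factors and their exponents do not depend on $k$. Collecting the positive and
the negative powers, and applying Proposition \ref{p:est} with $t+l$ in place
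of $t$, we obtain \eqref{eq:main}.
\qed

\medskip
\noindent
{\em Proof of Corollary 1.}
An entire function with $D(0)=1$ is a product $\prod(1-T/T_i)$ over its zeros,
and its maximum on $|T|\le q^{u+1}$ is $\prod\max(1,q^{u+1}/|T_i|)$. Each zero
in $|T|\le q^u$ contributes a factor of at least $q$. Take $u=sk+t$ and apply
\eqref{eq:main} to $D_k^+$ and $D_k^-$.
\qed

\section{Families of varieties and their zeta functions}
\label{fam}

The passage from families to isocrystals rests on the following known result.

\begin{prop}
\label{p:gen}
Let $f:Y\to X$ be a morphism of affine varieties over $\FF_q$. There are a
dense open set $X_0\subset X$ and finitely many overconvergent $F$-isocrystals
$M^i$ on $X_0$ such that, for all $m$ and all $x\in X_0(\FF_{q^m})$,
\[
Z(Y_x/\FF_{q^m},T)=\prod_i\det\big(1-TF_{x,m}\,|\,M^i\big)^{(-1)^{i+1}}.
\]
\end{prop}

This is part of the six functor formalism for overholonomic arithmetic
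$\mathcal D$-modules with Frobenius structure; see Abe--Caro
\cite[Section 1]{AC} and Abe \cite{Ab}. The direct image with compact supports
of the constant object is a bounded overholonomic complex whose formation
commutes with base change. On a smooth dense open set its cohomology objects
are overconvergent $F$-isocrystals. The displayed identity is then the trace
formula for the fibre.

\medskip
\noindent
{\em Proof of Corollary 2.}
The function $Z_{s,k}(f,T)$ is multiplicative for decompositions of $X$, and
of $Y$, into locally closed subsets. We may therefore assume that both are
affine. By Proposition \ref{p:gen} and noetherian induction, $Z_{s,k}(f,T)$ is
a finite product of functions $L_{s,k}(M,T)^{\pm1}$, where the $M$ are
overconvergent $F$-isocrystals on subvarieties of $X$ and do not depend on
$k$. If $r$ is the largest of their ranks, Corollary 1 gives the result with
$D=\dim X+r-1$.
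\qed

\section{A family of curves of genus four}
\label{ex}

In this section $q=p\equiv1\pmod5$, so that $p\ge11$, and $f$ is the family
\eqref{eq:curve}. We fix a prime $\ell\ne p$ and embeddings of $\overline\QQ$
into $\CC$, $\CC_p$ and $\overline\QQ_\ell$.

\subsection{Slopes and monodromy.}
The family lifts to a smooth proper family in characteristic $0$. Its relative
$H^1$ is therefore an overconvergent $F$-isocrystal over $\QQ_p$ \cite{Be}.
The group $\mu_5\subset\FF_p^\times$ acts on $w$, and its characters take
values in $\ZZ_p$. So $H^1=M_1\oplus\cdots\oplus M_4$, where $M_i$ has rank
two and $\mu_5$ acts on it as on $dz/w^i$. A basis of holomorphic
differentials is
\[
dz/w^2,\quad dz/w^3,\quad dz/w^4,\quad z\,dz/w^4.
\]
The Hodge slopes of the four summands are thus $(0,0)$, $(0,1)$, $(0,1)$ and
$(1,1)$. The Newton polygon lies above the Hodge polygon and has the same end
points \cite[Theorem 1.4.1]{Ka2}. Hence $M_1$ is a unit root isocrystal, the
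slope $0$ has multiplicity at most one in $M_2$ and in $M_3$, and it does not
occur in $M_4$. It follows that
\begin{equation}
\label{eq:split}
Z_{0,k}(f,T)=Z(X,T)\prod_{i=1}^3L_{0,k}(M_i,T)^{-1}.
\end{equation}

Let $\mathcal F$ be the summand of $R^1f_*\overline\QQ_\ell$ corresponding to
$M_1$. It is pure of weight one. It has the same Frobenius eigenvalues as
$M_1$, because in both theories the trace of a power of Frobenius composed
with an element of $\mu_5$ is given by counting fixed points.

Over $\CC$ the four summands are Galois conjugates of one local system defined
over $\QQ(\mu_5)$. The periods of $dz/w^2$ satisfy the hypergeometric equation
with parameters $(2/5,1/5;4/5)$, whose three exponent differences are $1/5$.
By Schwarz's theorem its projective monodromy group is the hyperbolic triangle
group $(5,5,5)$, which is Zariski dense in $\mathrm{PGL}_2$. So for each
summand the Zariski closure of the monodromy group contains $\mathrm{SL}_2$.

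These sheaves are lisse on $\mathbb P^1\setminus\{0,1,\infty\}$ over
$\ZZ[\mu_5,1/5\ell]$. They are therefore tame, and their geometric monodromy
groups are the same in all fibres \cite[Section 8.17]{Ka3}. In particular
every $\Sym^k\mathcal F$ is geometrically irreducible.

\begin{lem}
\label{l:rat}
For $k\ge3$ the function $L_{0,k}(M_1,T)$ is rational, and its poles lie in the
$p$-adic disc $|T|\le p$. Let $\nu(k)$ be their number. Then for every $m$, in
the complex absolute value,
\begin{equation}
\label{eq:weil}
\Big|\sum_{x\in X(\FF_{p^m})}(\lambda_1^k+\lambda_2^k)\Big|_\infty
\le(2\nu(k)+2)\,p^{m(k+1)/2},
\end{equation}
where $\lambda_1,\lambda_2$ are the eigenvalues of $F_{x,m}$ on $M_1$.
\end{lem}

\begin{proof}
We have
\[
L_{0,k}(M_1,T)=\frac{L(\Sym^k\mathcal F,T)}
{L(\Sym^{k-2}\mathcal F\otimes\det\mathcal F,T)}.
\]
Both sheaves are tame, pure of weight $k$, and geometrically irreducible of
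rank at least two. So their $H^0_c$ and $H^2_c$ vanish. Since $X$ has Euler
characteristic $-1$, the numerator and denominator are polynomials of degrees
$k+1$ and $k-1$. After cancellation there remain $\nu(k)$ poles and
$\nu(k)+2$ zeros. By Deligne's theorem \cite[3.3.1]{De} their reciprocals have
complex absolute value at most $p^{(k+1)/2}$. Taking logarithms of the
$L$-function gives \eqref{eq:weil}.

The denominator is also the $L$-function of the overconvergent unit root
isocrystal $\Sym^{k-2}M_1\otimes\det M_1$. By the trace formula \cite{ELS} its
reciprocal roots are eigenvalues of Frobenius on rigid cohomology with compact
supports. For a unit root isocrystal on a curve these eigenvalues have slopes
in $[0,1]$ \cite[Theorem 5.4.1]{Ke2}.
\end{proof}

\subsection{Many poles.}
Let $\Omega$ be the compositum of the quadratic extensions of $\QQ_p$. It
contains all the Frobenius eigenvalues of the $M_i$. Its residue field is
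$\FF_{p^2}$, so $\lambda^{p^2-1}$ is a principal unit for each unit
$\lambda\in\Omega$. Since $[\Omega:\QQ_p]=4<p-1$, the only root of unity among
the principal units of $\Omega$ is $1$.

\begin{lem}
\label{l:many}
The function $\nu(k)$ is unbounded on $\mathcal K\cap O$ for every nonempty
open set $O\subset\ZZ_p$.
\end{lem}

\begin{proof}
Fix $m$. List the $N=2(p^m-2)$ eigenvalues of the $F_{x,m}$ on $M_1$, for
$x\in X(\FF_{p^m})$, as $\lambda_1,\dots,\lambda_N$. The algebraic numbers
\[
\omega_i=\lambda_i^{p^2-1}p^{-m(p^2-1)/2}
\]
have complex absolute value $1$.

The group they generate is torsion free. Indeed, suppose that
$\prod\omega_i^{n_i}$ is a root of unity. The $\lambda_i$ are $p$-adic units,
so taking valuations gives $\sum n_i=0$. The product is then a principal unit
of $\Omega$, and hence equals $1$.

Let $\Gamma$ be the closure of the group generated by
$\omega=(\omega_1,\dots,\omega_N)$ in the compact torus $(S^1)^N$. Its
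character group is isomorphic to the group generated by the $\omega_i$. So
$\Gamma$ is connected, and has no proper closed subgroup of finite index. It
follows that the powers $\omega^l$ are dense in $\Gamma$ when $l$ runs through
any infinite arithmetic progression of positive integers. In particular they
come arbitrarily close to the identity.

The set of $l>0$ with $(p^2-1)l\in O$ contains such a progression. So there is
$k=(p^2-1)l\in\mathcal K\cap O$ with $\operatorname{Re}\omega_i^l\ge1/2$ for
all $i$. For this $k$ the left side of \eqref{eq:weil} is at least
$(p^m-2)p^{mk/2}$, and hence
\[
2\nu(k)+2\ge(p^m-2)\,p^{-m/2}.
\]
Since $m$ was arbitrary, the lemma follows.
\end{proof}

\subsection{Passage to $p$-adic weights.}
For $\kappa\in\ZZ_p$ define $\mathcal L_i(\kappa,T)$ by \eqref{eq:L}, for
$M_i$ and $s=0$, with $(\lambda^{p^2-1})^{\kappa/(p^2-1)}$ in place of
$\lambda^k$. Each coefficient is continuous in $\kappa$. For $k\in\mathcal K$
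we have $\mathcal L_i(k,T)=L_{0,k}(M_i,T)$, so the coefficients lie in $\QQ_p$
for all $\kappa$. The $k$-th powers of eigenvalues of positive slope tend to
$0$ as $k\to+\infty$. Hence the limit $\mathcal Z_\kappa$ exists, and
\begin{equation}
\label{eq:lim}
\mathcal Z_\kappa(T)=Z(X,T)\prod_{i=1}^3\mathcal L_i(\kappa,T)^{-1}.
\end{equation}

\medskip
\noindent
{\em Proof of Theorem 2.}
By Corollary 1 with $\rho=1$, the numbers of zeros and poles of
$L_{0,k}(M_2,T)$ and $L_{0,k}(M_3,T)$ in $|T|\le p$ are bounded independently
of $k$. Part (a) follows from \eqref{eq:split} and Lemmas \ref{l:rat} and
\ref{l:many}.

For (b), we first show that $\mathcal L_2(\kappa,T)$ and
$\mathcal L_3(\kappa,T)$ are meromorphic on $\CC_p$ for every $\kappa$. For
$\rho=1$ the bound \eqref{eq:main} does not depend on $k$. So each coefficient
of $D_k^\pm$ stays in a compact subset of a fixed local field. Take a sequence
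in $\mathcal K$ tending to $\kappa$. Along a subsequence the $D_k^\pm$ converge
coefficientwise. The limits satisfy \eqref{eq:main}, so they are entire, and
their quotient is $\mathcal L_i(\kappa,T)$. By \eqref{eq:lim} it is now enough
to prove (b) for $\mathcal L_1(\kappa,T)$.

For an integer $J\ge1$ let $\mathcal Q_J$ be the compact set of polynomials
$Q\in\QQ_p[T]$ of degree at most $J$, with $Q(0)=1$ and with coefficients of
absolute value at most $J$. Let $\Sigma_J$ be the set of $\kappa\in\ZZ_p$ for
which some $Q\in\mathcal Q_J$ satisfies
\[
Q(T)\,\mathcal L_1(\kappa,T)=\sum_{l\ge0}c_lT^l,\qquad
|c_l|\le J\,p^{-l(1+1/J)}\quad\text{for all }l.
\]
By compactness and continuity $\Sigma_J$ is closed. If
$k\in\mathcal K\cap\Sigma_J$, then $Q(T)L_{0,k}(M_1,T)$ has no poles in
$|T|\le p$, so $\nu(k)\le J$ by Lemma \ref{l:rat}. Lemma \ref{l:many} shows
that $\Sigma_J$ has empty interior. By Baire's theorem the complement of
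$\bigcup_J\Sigma_J$ is a dense $G_\delta$.

Finally, suppose that $\mathcal L_1(\kappa,T)$ is meromorphic on a disc of
radius greater than $p$. By Weierstrass preparation there is $Q\in\CC_p[T]$,
with $Q(0)=1$, such that $Q\mathcal L_1$ converges on a closed disc of radius
greater than $p$. The coefficients of $Q$ span a finite dimensional
$\QQ_p$-vector space. Apply to them a linear form on this space which sends
$1$ to $1$. The form is continuous and $\mathcal L_1$ has coefficients in
$\QQ_p$, so we obtain a polynomial in $\QQ_p[T]$ with the same properties.
Hence $\kappa\in\Sigma_J$ for $J$ large. This proves (b).
\qed

\end{document}
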